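# Optimal evaluation of AND–OR trees and optimality of coarse-to-fine search are PSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an AND–OR tree of independent, costly tests, in what adaptive order should the tests be performed to minimize the expected cost of evaluating the tree? This problem has been studied since the 1970s, and it was not known to be NP-hard. We prove that it is PSPACE-complete. This holds at depth three with unit costs, and at depth four with unit costs and fair coins. Both depths are best possible. For the hierarchical testing designs of Blanchard and Geman, we prove that deciding whether coarse-to-fine search is optimal is PSPACE-complete under Turing reductions, even when their sufficient condition holds at every node except the root.

## 1. Introduction

Blanchard and Geman [1] ask when the cheapest way to use a hierarchy of independent tests is to proceed from coarse to fine. Their fixed-powers problem is a special case of the following one.

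A *read-once formula* $f$, also called an AND–OR tree or series-parallel system, is an AND/OR formula in which each of $N$ variables occurs once. Its *depth* is the largest number of gates on a root-to-leaf path. The variables are independent with given rational probabilities. Testing a variable $v$ costs $c_v>0$, and the test *passes* if $v=1$ and *fails* otherwise. A *strategy* is a decision tree that tests variables until their values logically determine $f$. We write OPT for the least expected cost of a strategy.

### Previous results

Optimal strategies can be found in polynomial time in three main cases:

- depth two (Boros and Ünlüyurt [2]; Greiner, Hayward, Jankowska and Molloy [7]);
- depth three with identical costs and probabilities [2];
- balanced trees with identical tests (Tarsi [13]).

For general trees there is an exponential-time dynamic program [7]. The nonadaptive unit-cost variant has an 8-approximation [9]. See [14] for a survey.

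Hardness was known only for more general problems. Evaluation is NP-hard if variables may repeat or be correlated [7]. Computing OPT is #P-hard for connectivity testing in general graphs [8]. For arbitrary formulas, Zong, Lehtonen and Rintanen [15] prove #P-hardness and membership in PSPACE.

For read-once formulas, even NP-hardness has been open for about fifty years [11]. In late 2026, Diwan, Hellerstein, Khanna and Song [6] single it out as the most notable stochastic probing problem with this status.

### New results

**Theorem A.** *Deciding whether $\mathrm{OPT}\le K$ for a read-once formula is PSPACE-complete. In each of the following cases it remains PSPACE-complete, and finding the first test of an optimal strategy is PSPACE-hard:*

*(a) depth three, unit costs, and probabilities in $(0,1)$ with numerators and denominators at most $N^{O(1)}$;*

*(b) depth four, unit costs, and all probabilities equal to $1/2$.*

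*In case (a) there is an absolute constant $C$ such that it is PSPACE-hard to approximate OPT within a factor $1+N^{-C}$, or to find the first test of a strategy within that factor of optimal.*

By [2], neither depth can be lowered unless P = PSPACE. Part (a) excludes a fully polynomial approximation scheme under the same assumption. Part (b) has no numerical data at all: it concerns the average-case decision-tree complexity of the formula. We also exclude short descriptions of optimal strategies, however long it takes to find them.

**Corollary A′.** *Suppose that every instance in case (a) has a $(1+N^{-C})$-optimal strategy whose next-test rule is computed by a circuit of size $N^{O(1)}$. Then PSPACE = MA.*

In the model of [1], *attributes* are sets of patterns. They form a tree under inclusion, with the singletons as leaves. Attribute $A$ has a test $X_A$ of cost $c(A)$. It returns 0 with probability $\beta(A)$, its *power*, and this rules out all patterns in $A$. Tests are independent, and each surviving pattern costs $c^*$ to postprocess. The *coarse-to-fine* (CTF) strategy tests an attribute exactly when all its ancestors have been tested and have returned 1.

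Corollary 1 of [1] states that CTF is optimal if every attribute satisfies

$$\frac{c(A)}{\beta(A)}\le\sum_{B\text{ child of }A}\frac{c(B)}{\beta(B)},\tag{1}$$

where the right side is $c^*$ for a singleton. The authors note that (1) is not necessary. We show that no polynomial-time checkable condition is both necessary and sufficient, unless P = PSPACE.

**Theorem B.** *Deciding whether CTF is optimal is PSPACE-complete under polynomial-time Turing reductions. This holds for three-level hierarchies that satisfy (1) at every attribute except the root, with any fixed rational root power $\beta\in(0,1]$.*

The formulas in Theorem A do not have the shape of these hierarchies, so Theorem B needs a second reduction. It uses *stochastic minimum knapsack*. Here item $i$ has a positive integer weight $w_i$, a test cost $c_i$ and an independent success probability $p_i$. One tests items until the successful weight reaches a target $W$ or no item remains. Numbers are written in binary.

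**Theorem C.** *The decision versions of stochastic minimum knapsack and of minimum-expected-cost evaluation of a linear threshold function are PSPACE-complete, with all $p_i\in(0,1)$.*

These two problems were known to be NP-hard and to admit constant-factor approximations [3, 5].

Section 8 adds a short positive result. It proves the variable-power CTF conjecture of [1] in the setting of the simulations reported there.

**Idea of the proof of Theorem A.** The formula is a conjunction of components, and each component can be certified along two routes. The first test on a route commits the strategy to that route. The remaining tests almost surely pass, so they are postponed and then performed in decreasing order of risk. The expected saving from early termination is a sum, over pairs of tests, of the larger of the two risks. The kernel $\max(w,w')$ is negative definite on signed measures of total mass zero. The cost therefore contains the squared norm of a sum of vectors selected by the commitments, and minimizing this norm is a PSPACE-hard game.

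## 2. Preliminaries

A *state* $\sigma$ is a partial assignment, and the untested variables keep their product distribution. Let $V(\sigma)$ be the optimal expected remaining cost. Let $Q(\sigma,v)$ be the optimum among strategies that test $v$ next. The *regret* of that move is $Q(\sigma,v)-V(\sigma)$. A strategy is optimal exactly when every move it makes with positive probability has regret zero.

In all our problems, the Bellman recursion has polynomial depth and involves numbers of polynomial length. Evaluating it depth first proves membership in PSPACE, so only hardness remains.

We reduce from a game against nature, in the sense of Papadimitriou [10]. A *balancing game* has rounds $j=1,\dots,n$, each with two vectors $u_j^0,u_j^1\in\{-1,0,1\}^m$. There are two kinds of round:

- In a *chance round*, a fair coin selects $b_j\in\{0,1\}$.
- In a *choice round*, the player selects $b_j$ knowing $b_1,\dots,b_{j-1}$. Here we require $u_j^1=-u_j^0$.

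The outcome is $Z=\sum_j u_j^{b_j}$.

**Lemma 1.** *Let $\Pi\in\mathrm{PSPACE}$. From an input $x$ one can construct balancing games $G_x$ and $G'_x$ in polynomial time, with the following properties.*

1. *If $x\in\Pi$, some policy for $G_x$ always achieves $Z=0$. Otherwise every policy has $\Pr(Z\ne0)\ge1/2$.*
2. *Round 1 of $G'_x$ is a choice round. Some policy with $b_1=\mathbf 1\{x\in\Pi\}$ always achieves $Z=0$. Every policy with the other value of $b_1$ has $\Pr(Z\neq0)\ge1/2$.*

*Proof.* By Shamir's theorem [12], $\Pi$ has a public-coin interactive proof with perfect completeness and soundness error at most $1/2$. Make each prover bit a choice round and each coin a chance round.

By the Cook–Levin construction, a transcript is accepted exactly when it extends to a satisfying assignment of a polynomial-size CNF with three distinct variables per clause. Append the auxiliary variables as choice rounds.

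Use one coordinate for each clause. Coordinate $k$ of $u_j^b$ is $+1$ if setting variable $j$ to $b$ makes its literal in clause $k$ true. It is $-1$ if the literal becomes false, and $0$ if the variable does not occur in the clause. For each $k$, append two choice rounds with vectors $\pm e_k$. Finally, append a chance round whose two vectors both equal $(-1,\dots,-1)$.

The three literals of a clause contribute $-1$, $1$ or $3$ if the clause is satisfied, and $-3$ otherwise. The appended rounds contribute $1$, $-1$ or $-3$, as the player chooses. So the coordinate can be made zero exactly when the clause is satisfied. This gives $G_x$.

For $G'_x$, let the prover's first bit select between the protocols for $\Pi$ and for its complement, padded to the same message pattern. ∎

## 3. The construction

Fix a balancing game. We treat two versions of the construction together. The *unit* version will give Theorem A(a), and the *dyadic* version will give A(b).

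| | unit | dyadic |
|---|---|---|
| weights in block $k$, for $1\le k\le m$ | $4k,\ 4k+1,\ 4k+2,\ 4k+3$ | $16^k\cdot(1,2,4,8)$ |
| signed measure $d_k$ on these weights | $(1,-3,3,-1)$ | $(4,-8,5,-1)$ |
| $\lambda_k$ | $6$ | $52\cdot16^k$ |
| $r_j$ | $n+1-j$ | $2^{n-j}$ |
| $\rho_j$ | $3r_j^2q^2$ | $2r_j^2q^2$ |
| cost $c_v$ | $1$ | $\Pr(v=1)$ |

The small parameter $q$ is fixed below. Put $\varepsilon=q^5$ and $\langle u,u'\rangle=\sum_k\lambda_ku_ku'_k$, with associated norm $\|\cdot\|$.

### Encoding vectors as multisets

Identify a multiset of weights with its counting measure. For finitely supported signed measures, define

$$\#\mu=\sum_w\mu(w),\qquad s(\mu)=\sum_w w\,\mu(w),\qquad B(\mu,\nu)=\sum_{w,w'}\max(w,w')\,\mu(w)\nu(w').$$

Let $\mu_0$ contain eight copies of every weight in every block, and put $L=\#\mu_0=32m$. Let $\delta_w$ be the unit mass at $w$.

**Lemma 2.** *Let $\bar\mu,\bar\nu\in\{\mu_0,\ \mu_0+2\delta_1\}$ and $u,u'\in\{-1,0,1\}^m$. Put $\mu=\bar\mu+\sum_ku_kd_k$ and $\nu=\bar\nu+\sum_ku'_kd_k$. Then $\mu$ and $\nu$ are multisets, and*

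$$\#\mu=\#\bar\mu,\qquad s(\mu)=s(\bar\mu),\qquad B(\mu,\nu)=B(\bar\mu,\bar\nu)-\langle u,u'\rangle .$$

*Proof.* The entries of $d_k$ are at most 8 in absolute value, and $\#d_k=s(d_k)=0$. This proves everything except the last identity.

It also shows that $B(d_k,\delta_w)=0$ when $w$ is at most the least weight of block $k$, or at least the greatest. At the two middle weights, $B(d_k,\delta_w)$ takes the values $1,-1$ in the unit version and $4\cdot16^k,-4\cdot16^k$ in the dyadic version. Hence $B(d_k,\mu_0)=B(d_k,\delta_1)=0$, $B(d_k,d_l)=0$ for $l\ne k$, and $B(d_k,d_k)=-\lambda_k$. Now expand $B(\mu,\nu)$ bilinearly. ∎

### The formula

Define

$$f=\bigwedge_{j=1}^n g_j,\qquad g_j=\bigvee_{b=0}^1\Big(a_j^b\wedge\bigwedge_{v\in T_j^b}v\Big).$$

We call $g_j$ a *component* and its two terms *routes*. Route $b$ has *head* $a_j^b$ and *tail* $T_j^b$.

The tail $T_j^b$ has one variable for each element of the multiset $\mu_0+\sum_k(u_j^b)_k\,d_k$, and that element is the variable's *weight*. In a chance round, $T_j^1$ also has two variables of weight 1. These tails have length $L+2$, and all others have length $L$.

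The failure probabilities are as follows.

| round | $a_j^0$ | $a_j^1$ | weight $w$ in $T_j^0$ | weight $w$ in $T_j^1$ |
|---|---|---|---|---|
| choice | $r_jq$ | $r_jq$ | $\varepsilon w/(r_jq)$ | $\varepsilon w/(r_jq)$ |
| chance | $1/2$ | $\rho_j$ | $\varepsilon w/\rho_j$ | $\varepsilon w$ |

Call this instance $I$. The heads with failure probability $1/2$ are the *fair heads*.

### The parameter $q$

Let $\Lambda$ be the maximum of $N$, all the weights and all the $r_j$. It does not depend on $q$. We write $O^*(y)$ for a quantity of absolute value at most $\Lambda^{O(1)}y$, with an absolute exponent.

Let $q$ be the largest power of $1/2$ that is at most $\Lambda^{-C_0}$. The absolute constant $C_0\ge3$ is chosen so that each of the finitely many estimates $O^*(q^i)$ below, for $i\ge1$, is at most $q^{i-1}/100$.

All numbers have polynomial length, and all probabilities lie in $(0,1)$. Every cost lies in $[1/2,1]$. Every tail variable fails with probability $O^*(q^3)$. In the unit version $\Lambda=N$. In the dyadic version every failure probability is a power of $1/2$.

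## 4. Optimal strategies play the game

The *head procedure* of component $j$ starts by testing one head. This must be $a_j^0$ in a chance round, and may be either head in a choice round. If that head fails, the procedure tests the other one. The route whose head passes is *selected*. If both heads fail, then $f=0$.

The *canonical procedure* has two phases.

1. *Head phase.* Run the head procedures in the order $j=1,\dots,n$, stopping if $f=0$.
2. *Tail phase.* Test the variables of the selected tails, in any order, until one fails or all have passed.

A strategy is *canonical* if it follows this procedure. Its behavior after a tail failure is unrestricted.

**Lemma 3.** *At any state reached by the canonical procedure before it ends, every move that the procedure does not allow has regret at least $q^2/4$. In particular, every optimal strategy is canonical.*

*Proof.* We use two auxiliary instances on the same formula.

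- In $I'$, every tail variable passes surely and costs 1.
- In $I''$, every variable other than the fair heads passes surely and costs 1.

Strategies must still determine $f$ logically. For any state and any strategy, the expected remaining costs in $I$ and $I'$ differ by $O^*(q^3)$, and those in $I'$ and $I''$ differ by $O^*(q)$. The same bounds therefore hold for regrets. It suffices to prove a regret of at least $q^2/2$ in $I'$.

Call a state *orderly* if $f$ is undetermined and the state can be reached in the following way. First interleave the head procedures arbitrarily. Then, only if every component has a selected route, test and pass some variables of the selected tails.

A component without a selected route is *open*. A *proper* move is a next step in the head procedure of an open component. If no component is open, a proper move is a test in a selected tail.

**Step 1. In $I'$, every improper move at an orderly state has regret at least $q^2$.** There are three kinds of improper move.

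*(i) Testing a tail variable $v$ while some component is open.* At such a state $\Pr(f=0)\ge q^2$. Given a strategy that begins with $v$, run its continuation for $v=1$ without testing $v$. If the continuation concludes that $f=0$, the conclusion is valid by monotonicity. Otherwise test $v$ at the end, when it passes surely. This saves at least $\Pr(f=0)\ge q^2$.

For the other two kinds we work in $I''$. There every component has a route that passes surely, so a strategy must certify every component. By independence, $V$ is the sum of the optimal costs of the separate components. Regrets can thus be computed within one component.

*(ii) Testing the unselected route of a component that has a selected route.* The unselected route is either already refuted, or it has at least $L+1$ untested variables while the selected route has at most $L$. The move costs 1 and does not reduce the number of tests still needed. Its regret is 1.

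*(iii) Testing $a_j^1$ in an untouched chance component.* Let $c_0\le1$ be the cost of $a_j^0$. Starting with $a_j^0$ costs at most

$$c_0+\tfrac12L+\tfrac12(L+3)=c_0+L+\tfrac32.$$

Now suppose a strategy first pays 1 for $a_j^1$. Since $a_j^0$ is the only uncertain variable, the strategy then tests it with probability 0 or 1. In the first case it pays at least $L+2$ more. In the second case it pays at least $c_0+\frac12L+\frac12(L+2)$ more. The total is at least $c_0+L+2$, so the regret is at least $1/2$.

Moves of kinds (ii) and (iii) therefore have regret at least $1/2-O^*(q)\ge q^2$ in $I'$.

**Step 2. The order of the components.** We work in $I'$ and use the classical interchange argument for index rules.

For an open component $j$, let $\phi_j$ be the conditional probability that $g_j=0$. Let $t_j\ge1/2$ be the expected cost of the rest of its head procedure. Its *index* is $\gamma_j=\phi_j/t_j$. The tables give, for an untouched component in either version,

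$$\gamma_j=r_j^2q^2+O^*(q^3).\tag{2}$$

The index increases when the first head fails. Indeed, suppose the first and second heads have costs $c,c'$ and failure probabilities $\pi,\pi'$. The index then changes from $\pi\pi'/(c+\pi c')$ to $\pi'/c'$.

*Claim.* At an orderly state, let $j$ be an open component of largest index. Then proper moves in $j$ have regret zero, and a proper move in $k\neq j$ has regret at least $(\gamma_j-\gamma_k)/4$.

We induct on the number of untested heads. Make a proper move in $k\ne j$. By induction it is then optimal to move in a component of largest index as long as one is open, breaking ties in favor of $j$.

The resulting strategy starts with a block of one or two tests in $k$. A second test is made exactly when the first fails and leaves $k$ open with index above $\gamma_j$. Unless this block refutes $f$, it is followed by the entire remaining head procedure of $j$.

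Let $t'\ge1/2$ be the expected cost of the first block, and let $\phi'$ be the probability that it refutes $f$. Either the block is the whole remaining procedure of $k$, or $\phi'=0$. In both cases $\phi'\le\gamma_kt'$. Interchange the two blocks and keep the continuation. The expected cost falls by

$$[t'+(1-\phi')t_j]-[t_j+(1-\phi_j)t']=\phi_jt'-\phi't_j\ge(\gamma_j-\gamma_k)\,t_jt'\ge\frac{\gamma_j-\gamma_k}{4}.$$

This proves the bound for $k$. By Step 1 some proper move is optimal, so some proper move in $j$ is optimal. If $j$ has two proper moves, they are symmetric in $I'$, so both are optimal. The claim follows.

Finally, consider a state of the canonical head phase with current component $j$. Every other open component $k$ is untouched and has $k>j$, so $r_j^2-r_k^2\ge3$. By (2), $\gamma_j-\gamma_k\ge2q^2$. A proper move in $k$ therefore has regret at least $q^2/2$. Together with Step 1, this covers every disallowed move. ∎

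## 5. The cost of a canonical strategy

A canonical strategy induces a policy $\tau$ for the balancing game, as follows. Run the strategy as if all heads other than the fair heads pass, and let $b_j$ be the route selected in component $j$. Every deterministic policy arises in this way.

**Lemma 4.** *There is a rational number $K$, computable in polynomial time, with the following property. Suppose a canonical strategy induces $\tau$ and plays optimally from the start of its tail phase. Then its expected cost in $I$ is*

$$K+\frac\varepsilon2\,\mathbb E_\tau\|Z\|^2+O^*(q^6).$$

*Proof.* Let $\xi_j=1$ if the first head tested in component $j$ passes. Let $\xi_j=2$ if it fails and the second passes, and let $\xi_j=\bot$ if both fail.

The two heads of a choice round have the same distribution and the same cost. We may therefore generate the head phase from independent variables $\xi_1,\dots,\xi_n$ whose laws do not depend on the strategy. The cost of the head phase is a function of these variables.

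**The tail phase.** Fix a completed head phase in which no $\xi_j$ equals $\bot$. Let $T_j$ be the selected tail of component $j$, and let $u_j$ be its vector. Let $\pi_v$ be the failure probability of $v$.

Two numbers describe the unselected route. If $\xi_j=2$, put $\theta_j=1$ and $\ell_j=0$. If $\xi_j=1$, let $a$ be the unselected head and let $L'$ be the length of its tail. In this case put

$$\theta_j=\pi_a,\qquad \ell_j=c_a+(1-\theta_j)L'.$$

As long as its tests pass, the strategy tests $\bigcup_jT_j$ in some order $\prec$. For $v\in T_j$, let $n_{\rm in}(v)$ and $n_{\rm out}(v)$ count the later variables inside and outside $T_j$.

Suppose $v\in T_j$ is the first variable to fail. We claim that the optimal remaining cost in $I'$ is

$$V_v=\ell_j+(1-\theta_j)\,n_{\rm out}(v).$$

If $\xi_j=2$, then $f$ is refuted and $V_v=0$. Otherwise $a$ must be tested whatever its value. If it passes, its $L'$ tail variables must also be tested, and certifying the other components costs at least $n_{\rm out}(v)$. Testing $a$ first attains these bounds.

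In $I$, the first failure occurs at $v$ with probability $\pi_v+O^*(q^6)$. The optimal continuation then costs $V_v+O^*(q^3)$. It replaces the later tests in the order, each of which costs $1+O^*(q^3)$. Since $\pi_v=O^*(q^3)$, the expected cost from the start of the tail phase is

$$\sum_j\sum_{v\in T_j}\Big(c_v+\pi_v\big[\ell_j-n_{\rm in}(v)-\theta_j\,n_{\rm out}(v)\big]\Big)+O^*(q^6).$$

Consider a pair $v\prec v'$ with $v\in T_j$. It contributes $-\pi_v$ to this sum if $v'\in T_j$, and $-\theta_j\pi_v$ otherwise. Call $\theta_j\pi_v/\varepsilon$ the *effective weight* of $v$. Sorting by decreasing effective weight minimizes the contributions of all pairs simultaneously.

Let $\nu_j$ be the multiset of effective weights in $T_j$. The optimal cost from the start of the tail phase is then

$$\sum_jS_j-\varepsilon\sum_{i<j}B(\nu_i,\nu_j)+O^*(q^6),\tag{3}$$

where

$$S_j=\sum_{v\in T_j}(c_v+\pi_v\ell_j)-\sum_{\{v,v'\}\subseteq T_j,\ v\ne v'}\max(\pi_v,\pi_{v'}).$$

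**The term $S_j$ depends only on $\xi_j$.** In a chance round, $\xi_j$ determines the selected route. In a choice round, fix $\xi_j$ and let $\mu$ be the multiset of weights of the selected tail. Then $S_j$ depends on the route only through $\#\mu$, $s(\mu)$ and the sum of pairwise maxima, which is $(B(\mu,\mu)-s(\mu))/2$. Since $u_j^1=-u_j^0$, Lemma 2 shows that all three quantities agree for the two routes.

**The cross terms.** Call $j$ *overruled* if it is a choice round with $\xi_j=2$. By the table of failure probabilities, effective weights equal weights unless $j$ is overruled. If $j$ is overruled, they equal the weights divided by $r_jq$.

Let $\bar B_{ij}$ be the value that $B(\nu_i,\nu_j)$ would take with $u_i=u_j=0$. It depends only on $\xi_i$ and $\xi_j$. There are three cases.

- If neither round is overruled, Lemma 2 gives $B(\nu_i,\nu_j)=\bar B_{ij}-\langle u_i,u_j\rangle$.
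- If exactly one is overruled, say $i$, then all elements of $\nu_i$ exceed all elements of $\nu_j$. Hence $B(\nu_i,\nu_j)=s(\nu_i)\,\#\nu_j$, which equals $\bar B_{ij}$ by Lemma 2.
- If both are overruled, then $B(\nu_i,\nu_j)-\bar B_{ij}=O^*(1/q)$. This event has probability $O^*(q^2)$, so the difference contributes $O^*(\varepsilon q)=O^*(q^6)$ to the expected cost.

Define

$$K_0=\mathbb E\Big[\text{cost of the head phase}+\mathbf 1\{\text{no }\bot\}\Big(\sum_jS_j-\varepsilon\sum_{i<j}\bar B_{ij}\Big)\Big].$$

This number does not depend on the strategy. It is a sum of polynomially many terms. Each term is the expectation of a function of at most two of the independent $\xi_j$, multiplied by indicators $\mathbf 1\{\xi_i\ne\bot\}$. So $K_0$ can be computed exactly in polynomial time.

With probability $1-O^*(q)$, no $\xi_j$ equals $\bot$ and no round is overruled. On this event the selected routes are the play of $\tau$ against the fair coins $b_j=\mathbf 1\{\xi_j\neq1\}$ of the chance rounds. All the inner products are $O^*(1)$. By (3), the total expected cost is therefore

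$$K_0+\varepsilon\,\mathbb E_\tau\sum_{i<j}\langle u_i^{b_i},u_j^{b_j}\rangle+O^*(q^6).$$

The sum equals $\frac12\|Z\|^2-\frac12\sum_j\|u_j^{b_j}\|^2$. In both kinds of round, $\mathbb E_\tau\|u_j^{b_j}\|^2=\frac12(\|u_j^0\|^2+\|u_j^1\|^2)$. The lemma follows with

$$K=K_0-\frac\varepsilon4\sum_j\big(\|u_j^0\|^2+\|u_j^1\|^2\big).\qquad∎$$

## 6. Proof of Theorem A and Corollary A′

Apply the construction to $G_x$. If $Z\ne0$, then $\|Z\|^2\ge6$. Lemmas 1, 3 and 4 give, in both versions,

$$x\in\Pi\ \Rightarrow\ \mathrm{OPT}\le K+\varepsilon/4,\qquad x\notin\Pi\ \Rightarrow\ \mathrm{OPT}\ge K+\varepsilon.\tag{4}$$

Next apply it to $G'_x$, and put $b=\mathbf 1\{x\in\Pi\}$. Some strategy starting with $a_1^b$ costs at most $K+\varepsilon/4$. The best strategy starting with $a_1^{1-b}$ is canonical by Lemma 3, so it costs at least $K+\varepsilon$. Every other first move has regret at least $q^2/4$. Thus

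$$\text{every first test other than }a_1^b\text{ has regret at least }3\varepsilon/4.\tag{5}$$

**Part (a).** The unit version has depth three and unit costs. Since $1/q=N^{O(1)}$, its probabilities have polynomially bounded numerators and denominators. Choose $C$ so that $N^{-C}\le\varepsilon/(4N)$. As $\mathrm{OPT}\le N$, a factor $1+N^{-C}$ amounts to an additive error of at most $\varepsilon/4$. All the assertions about case (a) now follow from (4) and (5).

**Corollary A′.** Use the unit instance built from $G_x$. Merlin sends a circuit. Arthur treats it as a strategy, replacing any illegal output by the first untested variable. He estimates its expected cost to within $\varepsilon/8$ from $O(N^2/\varepsilon^2)$ random inputs, and accepts if the estimate is at most $K+3\varepsilon/4$.

If $x\in\Pi$, some polynomial-size circuit has cost at most $K+\varepsilon/2$. Otherwise every circuit has cost at least $K+\varepsilon$. Hence $\Pi\in\mathrm{MA}$.

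**Part (b).** In the dyadic instance, each variable $v$ fails with probability $2^{-k_v}$, where $k_v$ is polynomially bounded. Replace $v$ by the OR of a group of $k_v$ new fair bits of unit cost. The result is a read-once instance $\hat I$ of depth four and polynomial size.

The following lemma is a variant of the result on twin tests in [7]. Its proof uses the cost accounting of [1, Lemma 1].

**Lemma 5.** *We have $\mathrm{OPT}(\hat I)=2\,\mathrm{OPT}(I)$. If an optimal strategy for $\hat I$ starts in the group of $v$, then $v$ is an optimal first test for $I$.*

*Proof.* The decision to test a variable is independent of its value. In $I$, the expected cost therefore equals the expected number of passed tests. In $\hat I$ it equals twice that number.

A strategy for $I$ can be run in $\hat I$ by reading a group until a 1 appears or the group is exhausted. The number of passed tests is unchanged, so $\mathrm{OPT}(\hat I)\le2\,\mathrm{OPT}(I)$.

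Conversely, take an optimal strategy for $\hat I$. For each $v$, independently draw $y_v$ uniformly from $\{0,1\}^{k_v}\setminus\{0\}$. The strings $v\cdot y_v$ are independent and uniform, so we may run the strategy on them. Suppose it requests bit $i$ of group $v$. If $(y_v)_i=0$, answer 0 without testing. Otherwise answer $v$, testing it if it is not yet known.

Each passed test in $I$ corresponds to a distinct passed test in $\hat I$. Moreover, once the strategy has seen a 1 in a group, or has read the whole group, $v$ has been tested. When the strategy stops, $f$ is therefore determined.

We obtain a mixture of strategies for $I$ with expected cost at most $\mathrm{OPT}(\hat I)/2$. This proves the equality, and it shows that every strategy in the mixture is optimal. If the first request is bit $i$ of group $v$, then the strategies with $(y_v)_i=1$ start by testing $v$. ∎

Lemma 5, together with (4) and (5), proves part (b). ∎

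## 7. Knapsack and coarse-to-fine search

### Proof of Theorem C

We use the textbook digit encoding for subset sum. Exact filling was used as a source of PSPACE-hardness for stochastic packing by Dean, Goemans and Vondrák [4].

Take a quantified 3-CNF with variables $x_1,\dots,x_n$, quantified in that order. Write weights in base $n+7$, with one digit for each variable and one for each clause. The target $W$ has 1 in each variable digit and 4 in each clause digit. There are three kinds of item.

- *Literal item* $(j,b)$ has 1 in variable digit $j$ and in each clause satisfied by $x_j=b$. It succeeds with probability $1/2$ if $x_j$ is universal. If $x_j$ is existential, it succeeds with probability $1-\eta$, where $\eta=4^{-n}/(4n)$.
- *Exit item* $E_i$, for $1\le i\le n$, has 1 in variable digits $i,\dots,n$ and in every clause digit.
- Each clause has three *slack items*, each with 1 in that clause's digit.

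For now, exit and slack items succeed surely. An item of weight $w$ and success probability $p$ costs $pw$. Exit items carry an additional charge $\Delta=\eta^{2n}/2$. Let KN be the optimal expected cost.

No carries occur when weights are added. A set of weight exactly $W$ therefore has one of two forms:

- It contains exactly one exit item $E_i$, and its literal items assign exactly $x_1,\dots,x_{i-1}$.
- It contains no exit item, and its literal items form a full satisfying assignment.

Conversely, slack items complete any such choice of literal and exit items to weight $W$.

The sure items suffice to reach $W$, so every policy reaches it. The decision to test an item is independent of its outcome. The expected cost is thus

$$\mathbb E[\text{final successful weight}]+\Delta\,\mathbb E[\text{number of exit items tested}].$$

Testing $E_1$ and all the slack items costs $W+\Delta$. Each possible outcome has probability at least $\eta^{2n}>\Delta$. An optimal policy therefore ends at weight exactly $W$ on every possible outcome.

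At any stage of such a policy, all further literal tests might fail. So its successful literal items always assign a prefix of the variables. It follows that the policy only ever tests literal items of the first unassigned variable. We also have $\mathrm{KN}=W+\Delta(1-P)$, where $P$ is the probability that the optimal policy uses no exit item.

Let $\alpha=(3/4)^{n_\forall}$, where $n_\forall$ is the number of universal variables.

*Suppose the formula is true.* For each existential variable, test the item prescribed by a winning strategy. For each universal variable, try its two items in turn until one succeeds. Take the exit if a variable is left unassigned, and finish with slack items. This shows that

$$P\ge\alpha-n\eta=\alpha-4^{-n}/4.$$

*Suppose the formula is false.* Condition on all existential items being successful, an event of probability at least $1-2n\eta$. Consider only the literal tests of the optimal policy. Extend them so that they continue, in variable order, until the assignment is complete or both items of a universal variable have failed. This can only increase the probability of reaching a satisfying assignment.

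The extended rule completes an assignment with probability $\alpha$. Its history is determined by the values assigned so far, so it defines a strategy for the existential player. That strategy loses against some sequence of universal values, and this sequence occurs with probability at least $4^{-n}$. Hence

$$P\le\alpha-4^{-n}+2n\eta=\alpha-4^{-n}/2.$$

The values of KN in the two cases are separated by a gap of $\Delta4^{-n}/4$ at a computable location.

Finally, replace the success probability 1 by $1-\zeta$, keeping the costs. If there are $J$ items, the cost of every policy changes by at most $\zeta J\sum_ic_i$. The total successful weight of all items is now below $W$ with probability at most $\zeta J$. Outside this event, the knapsack problem and the evaluation of the threshold function have the same stopping rule. Their optimal costs thus also differ by at most $\zeta J\sum_ic_i$. A small enough $\zeta$ of polynomial length preserves the gap for both problems. ∎

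### Proof of Theorem B

As in [1, §4.5.4], regard postprocessing as an extra singleton test of power 1 and cost $c^*$. A strategy must then rule out every pattern.

For a forest $F$ of attributes and a reward $R$, define

$$G(F,R)=\max\ \mathbb E\big[R\cdot\mathbf 1\{\text{all patterns are ruled out}\}-\text{cost}\big].$$

The maximum is over testing procedures that may give up at any time.

**Step 1: encoding knapsack.** Take an instance from Theorem C. Put $p_{\min}=\prod_i\min(p_i,1-p_i)$, and choose an integer $M>\sum_ic_i/p_{\min}$.

The forest $F_M$ has a two-pattern attribute $A_i$ for each item, with cost $c_i$ and power $1-p_i$. Each of the two singletons below $A_i$ has power 1 and cost $Mw_i$. Put $R_M=M(2W-1)$. Let $c^*$ be a multiple of $M$ that exceeds $R_M$ and every $Mw_i$.

With $S=\sum_iw_iX_{A_i}$, we claim that

$$G_M:=G(F_M,R_M)=M\,\mathbb E(2W-1-2S)^+-\mathrm{KN}.\tag{6}$$

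Call the reward minus the singleton and postprocessing costs the *net payoff*. On each outcome it is a multiple of $M$ and is at most $M(2W-1-2S)^+$.

The following procedure attains this bound on every outcome. Run an optimal knapsack policy on the $A_i$, counting $X_{A_i}=1$ as a success. If the weight reaches $W$, give up. Otherwise test the singletons below the attributes that returned 1. This gives "$\ge$" in (6).

A procedure that misses the bound on some outcome loses at least $Mp_{\min}>\mathrm{KN}$ in expectation, so it is not optimal. A procedure that always attains the bound cannot stop with known weight below $W$ while some $A_i$ is untested. For consider the outcome on which all the untested $A_i$ return 0. To attain the bound there, the procedure would have to rule out their patterns without paying for them. So its tests of the $A_i$ include a complete knapsack policy, and they cost at least KN in expectation. This proves (6).

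It follows that $\mathrm{KN}=G_{2M}-2G_M$. Each $G_M$ lies in $[0,R_M]$ and has a known denominator of polynomial length. By binary search, it suffices to answer questions of the form "is $G_M\le\kappa$?" for rational $\kappa\in(0,R_M]$. From now on write $R=R_M$.

**Step 2: subtracting $\kappa$.** Choose $\omega\in(0,1)$ so that $\omega R$ is smaller than every test cost in $F_M$. Form $F^+$ by adding a new singleton $\{h\}$ with power $\omega$ and cost $\omega\kappa$.

Since $c^*>R$, the reward minus any postprocessing cost for $h$ is at most $R\cdot\mathbf 1\{X_{\{h\}}=0\}$. A procedure that starts with a test in $F_M$ therefore has negative expected gain. So does a procedure that starts by postprocessing $h$. After $X_{\{h\}}=1$ it is best to give up. Consequently

$$G(F^+,R)=\omega\,(G_M-\kappa)^+.\tag{7}$$

The optimal procedure just described performs only tests that CTF on $F^+$ would perform on the same outcome.

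Every attribute of $F^+$ satisfies (1), because $c_i/(1-p_i)\le M\le 2Mw_i$, $Mw_i\le c^*$ and $\kappa\le c^*$. By [1, Corollary 1], CTF is optimal on each tree of $F^+$. By independence it is optimal on the whole forest. Let $C_F$ be its expected cost.

**Step 3: adding the root.** Place above $F^+$ a root with power $\beta$ and cost $\beta R$. The resulting hierarchy has three levels, and its CTF cost is $\beta R+(1-\beta)C_F$.

Following [1, Lemma 1], charge the root test $R$ when it returns 0 and nothing when it returns 1. This leaves all expected costs unchanged. Consider any strategy.

- Given $X_{\rm root}=1$, the strategy must rule out all patterns within $F^+$. Its expected charge is at least $C_F$.
- Given $X_{\rm root}=0$, it either rules out all patterns within $F^+$ or pays $R$. Its expected charge is at least $R-G(F^+,R)$.

One strategy attains both bounds. It runs the optimal procedure for (7). If a pattern survives, it tests the root. If the root returns 1, it performs the remaining CTF tests. Therefore

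$$\mathrm{OPT}=\beta R+(1-\beta)C_F-\beta\omega\,(G_M-\kappa)^+.$$

So CTF is optimal exactly when $G_M\le\kappa$. Together with Step 1 and Theorem C, this completes the reduction. ∎

## 8. A positive result for variable powers

In the variable-power model of [1], each attribute may be tested once, at a power $\beta$ chosen by the strategy, for cost $\Gamma(|A|)\Psi(\beta)$. CTF optimality is proved there for one function $\Psi$. It is conjectured more widely on the basis of simulations with $\Gamma(k)=k$ and regular dyadic hierarchies. In that setting it holds for every continuous $\Psi$.

**Proposition D.** *Suppose that $\Gamma(k)=k$, that every pattern lies in the same number $D$ of attributes, and that $\Psi\ge0$ is continuous with $\Psi(0)=0$. Then a CTF strategy is optimal.*

*Proof.* Define $U_0=c^*$ and

$$U_l=\min_{0\le\beta\le1}\big[\Psi(\beta)+(1-\beta)U_{l-1}\big].$$

Taking $\beta=0$ shows that $U_l\le U_{l-1}$.

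Split the cost of each test equally among its patterns, so that each is charged $\Psi(\beta)$. Suppose a surviving pattern lies in $l$ untested attributes. We show by induction on $l$ that its expected future charge is at least $U_l$. If the strategy stops without testing any of these attributes, the charge is $c^*\ge U_l$. Otherwise, condition on the history up to the next such test, and let $\beta$ be its power. The expected charge is at least $\Psi(\beta)+(1-\beta)U_{l-1}\ge U_l$.

Every strategy therefore costs at least $U_D$ per pattern. The CTF strategy that uses a minimizing power at each level attains this bound. ∎

## 9. What remains open

Theorem A excludes inverse-polynomial relative error. It does not decide whether read-once formulas admit a constant-factor approximation. Theorem B concerns exact optimality with numbers written in binary, so it does not say that CTF search is far from optimal on the hard instances. Proposition D leaves the variable-power conjecture open for general subadditive $\Gamma$ and for leaves of unequal depth.
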